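\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\M}{\mathbf M}
\newcommand{\rO}{\mathrm O}
\newcommand{\ep}{\varepsilon}
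\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\pagestyle{plain}

\title{Deformations of generalized free fields and the classification of $\cW$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cG$ be a generalized free field (super)algebra with finitely many generators of weight at least one. Algebras of this kind are the large level limits of $\cW$-algebras. We show that every graded deformation of $\cG$ is a quantum Drinfeld--Sokolov reduction. More precisely, the deformations of $\cG$ over a complete local ring are classified by quadratic Lie superalgebra structures on a finite-dimensional $\fsl_2$-module, which is determined by the weights of the generators. It follows that if a one-parameter family of vertex operator superalgebras has limit $\cG$, then all but finitely many of its members are $\cW$-algebras of finite-dimensional Lie superalgebras. No restriction is placed on the number or the weights of the generators. This establishes the completeness of Drinfeld--Sokolov reduction for freely generated families with a nondegenerate classical limit, which has been expected since the work of Bowcock and Watts. As an application we obtain a uniqueness theorem for the family $\cW^k(\fg,f)$, for every simple Lie algebra $\fg$ and every nilpotent $f$.
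\end{abstract}

\maketitle

\section{Introduction}

Since the discovery of Zamolodchikov's $\cW_3$-algebra, $\cW$-algebras have been constructed in two ways. In the {\it direct method}, one prescribes the weights of the generators and solves the Jacobi identities for their operator product expansions (OPEs). In {\it quantum Drinfeld--Sokolov reduction}, one starts from a Lie superalgebra $\fg$ with an invariant form and an $\fsl_2$-triple, and obtains a freely generated vertex algebra $\cW^k(\fg,f)$ depending on a level $k$ \cite{FF,dBT,KRW,KW}. The basic classification problem is whether the second construction yields all the freely generated families that the first can produce.

Bowcock and Watts \cite{BW} showed that a family with a suitable classical limit determines a finite-dimensional Lie algebra with a distinguished copy of $\fsl_2$. This restricts the possible weights, but it does not show that the Lie algebra determines the OPEs. For the resulting completeness question, see also \cite{FORT,dBFH}. Answers are known for special lists of weights. Algebras generated by a Virasoro field and fields of weights $1$ and $3/2$ were classified by De Sole \cite{DS} under a quasi-classical hypothesis, following Fradkin and Linetsky \cite{FL}. Arakawa, Creutzig, Kawasetsu and Linshaw proved a uniqueness theorem for minimal $\cW$-algebras, and pointed to theorems of this kind as a general way to prove coincidences between vertex algebras \cite{ACKL}. This was later carried out for algebras of type $\cW(2,3,\dots,N)$ \cite{L} and for hook-type $\cW$-algebras \cite{CL2}. These arguments analyze the Jacobi identities for the weights at hand. To our knowledge, no result has been available for arbitrary weights.

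Our starting point is another observation of \cite{ACKL}: after rescaling, a minimal $\cW$-algebra tends to a {\it generalized free field algebra} as $k\to\infty$. The same holds for all $\cW^k(\fg,f)$ \cite{CL2}. We reverse this limit and determine all deformations of a generalized free field algebra.

\subsection{Deformations of generalized free field algebras}
Let $E=\bigoplus_\Delta E_\Delta$ be a finite-dimensional superspace, graded by weights $\Delta\in\frac12\Z$ with $\Delta\geq1$. A generalized free field algebra $\cG$ on $E$ is the vertex algebra freely generated by $E$ with
\begin{equation}\label{gff}
[a_\lambda b]=\langle a,b\rangle\,\lambda^{2\Delta-1},\qquad a\in E_\Delta,\ b\in E.
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is a nondegenerate even form for which distinct weight spaces are orthogonal. We attach to $\cG$ the $\fsl_2$-module
$$\fg=\bigoplus_\Delta E_\Delta\otimes V_{2\Delta-1},$$
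where $V_n$ is the irreducible module of dimension $n$. It carries a nondegenerate, even, supersymmetric, $\fsl_2$-invariant form $(\cdot|\cdot)$. Let $\rO$ be the group of even isometries of $\fg$ which commute with $\fsl_2$.

Let $\M$ be the space of even, skew-supersymmetric, $\fsl_2$-invariant trilinear forms on $\fg$. For a commutative $\C$-algebra $A$, an element $\mu\in A\otimes\M$ defines a bracket on $\fg_A=A\otimes\fg$ by $([a,b]|c)=\mu(a,b,c)$. We call $\mu$ a {\it Lie structure} if this bracket satisfies the Jacobi identity. Then $\fg_A$ is a {\it quadratic} Lie superalgebra, that is, one with a nondegenerate invariant form, and $\fsl_2$ acts on it by derivations.

Drinfeld--Sokolov reduction makes sense in this setting even if these derivations are outer. It produces a freely generated vertex algebra $\cW(\mu)$ over $A$, with $\cW(0)=\cG$. If $A=\C$ and the action comes from an $\fsl_2$-triple $\{e,h,f\}\subset\fg$, then $\cW(\mu)$ is the usual $\cW$-algebra $\cW^B(\fg,f)$ whose level is the form $B=(\cdot|\cdot)$.

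\begin{thm}\label{main}
Let $A$ be a complete Noetherian local $\C$-algebra with maximal ideal $\fm$ and residue field $\C$.
\begin{itemize}
\item[(a)] Every deformation of $\cG$ over $A$ is isomorphic to $\cW(\mu)$ for a Lie structure $\mu\in\fm\otimes\M$.
\item[(b)] Every isomorphism of deformations $\cW(\mu)\to\cW(\mu')$ is induced by a unique $g\in\rO(A)$ with $g\equiv1 \bmod \fm$ and $g\mu=\mu'$.
\end{itemize}
\end{thm}

Thus the versal deformation space of $\cG$ is the formal cone of Lie structures, as a scheme. We do not assume that the deformation has a Virasoro field or M\"obius symmetry, nor that its structure constants vanish at prescribed rates.

\subsection{One-parameter families}
We say that a one-parameter family of vertex algebras $\cW^k$ has a {\it free limit} if one of its fibers is a generalized free field algebra. Precise definitions are given in Section \ref{sect:va}. They cover the strongly finitely generated deformable families of \cite{CL1,ACKL}, and also allow the structure constants to be algebraic functions of the parameter.

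\begin{thm}\label{families}
Let $\cW$ be a one-parameter family with a free limit. For all but finitely many $k$, the fiber $\cW^k$ is isomorphic to $\cW(\mu_k)$ for a complex Lie structure $\mu_k$. If $\cW$ is conformal, then for all but finitely many $k$,
$$\cW^k\cong\cW^{B_k}(\fg_k,f_k)$$
for a finite-dimensional complex Lie superalgebra $\fg_k$ with a nondegenerate invariant form $B_k$ and an $\fsl_2$-triple (possibly zero) containing $f_k$.
\end{thm}

Conversely, every quadratic Lie superalgebra with an $\fsl_2$-triple gives such a family, so non-reductive algebras must be allowed. There is also a version which does not mention families.

\begin{cor}\label{weak}
The vector of structure constants of $\cG$ has a Zariski open neighborhood $U$ with the following property. Let $\cV$ be a conformal vertex algebra, freely generated by fields with the same weights and parities as the generators of $\cG$. If its structure constants lie in $U$, then $\cV$ is isomorphic to some $\cW^B(\fg,f)$.
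\end{cor}

\subsection{Uniqueness of $\cW$-algebras}
The first-order terms of the OPEs of a family at a free limit define a Lie bracket on $\fg$. We call the result the {\it wedge algebra} of the family. It is the Lie algebra of Bowcock and Watts.

\begin{thm}\label{unique}
Let $\cW$ be a one-parameter family with a free limit. For all but finitely many $k$, the following hold.
\begin{itemize}
\item[(a)] Suppose that the wedge algebra is a semisimple Lie algebra with simple ideals $\fs_i$, and that $f\in\fsl_2$ acts on $\fs_i$ as $\ad f_i$. Then $\cW^k\cong\bigotimes_i\cW^{\ell_i}(\fs_i,f_i)$ for some levels $\ell_i$.
\item[(b)] Suppose that $\cW$ is conformal and has exactly one generator of weight $2$. Suppose also that the weight one subspace of $\cW^k$ acts faithfully on the space of generators of weight greater than one. Then $\cW^k\cong\cW^{\ell}(\fg,f)$ for a simple Lie superalgebra $\fg$.
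\end{itemize}
\end{thm}

In particular, for a simple Lie algebra $\fg$ and any nilpotent $f$, the family $\cW^k(\fg,f)$ is determined by its wedge algebra, up to reparametrization and finitely many fibers.

\subsection{Method and scope}
The proof of Theorem \ref{main} has three steps. First, the space of first-order deformations of $\cG$ has dimension at most $\dim\M$. Second, reduction embeds $\M$ in this space, so the cone of Lie structures is a closed subscheme of the versal deformation space with the same tangent space. Third, the Jacobi identity of $\mu$ is already forced at second order. Since the cone is cut out by quadrics, Nakayama's lemma shows that the two spaces agree, and no higher-order OPE has to be computed.

The first step adapts the computation of Poisson cohomology for constant coefficient operators due to Getzler \cite{G} and De Sole and Kac \cite{DSK2}. For related computations for particular vertex algebras, see \cite{BDSK,KQ}. The second step uses the complex of \cite{dBT,KRW,KW}, and the third is a version of the argument of \cite{BW}. The result parallels the principle in physics that topological higher spin theories in three dimensions are Chern--Simons theories \cite{GMS}, which we do not use.

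Our results do not cover families whose generators satisfy relations, such as the orbifolds and cosets of \cite{ACKL,dBFH}. Nor do they cover algebras with infinitely many generators, or families without a free limit.

\section{Vertex algebras}\label{sect:va}
We follow the conventions of \cite{K}, and write $[a_\lambda b]=\sum_{n\geq0}\frac{\lambda^n}{n!}a_{(n)}b$. A vertex algebra means a vertex superalgebra over a commutative $\C$-algebra, with a $\frac12\Z$-grading by weight. Parity and weight are independent, and homomorphisms preserve both. Formulas are written for even elements of $\fg$ and $E$; the general case follows by the Koszul sign rule. A vertex algebra is {\it freely generated} by an ordered set if the ordered Wick monomials in these elements and their derivatives form a basis. The {\it structure constants} are the coefficients in this basis of the products $a_{(n)}b$, $n\geq0$, of generators.

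\subsection{Generalized free field algebras}
We identify $\cG$ with the free supercommutative algebra on $\C[\partial]\otimes E$, by applying polynomials in the creation operators to the vacuum. Then $\partial$ and the operators $a_{(n)}$, for $a\in E$ and $n\geq0$, are derivations of this polynomial algebra. Moreover
\begin{equation}\label{vanish}
a_{(n)}=0\qquad\text{for } a\in E_\Delta,\quad 0\leq n\leq2\Delta-2.
\end{equation}

Let $e,h,f$ be the standard basis of $\fsl_2$, and let $\fg_j$ be the $j$-eigenspace of $h/2$. We identify $E$ with $\fg^f=\ker f$, so that $E_{s+1}=\fg^f\cap\fg_{-s}$. For $a\in E_{s+1}$, define $a_0,\dots,a_{2s}$ by
$$a_0=a,\qquad a_i\in\C e^ia,\qquad fa_i=a_{i-1}.$$
Skew-symmetry of \eqref{gff} says that $\langle a,b\rangle=(-1)^{2\Delta}\langle b,a\rangle$. Hence there is a unique invariant supersymmetric form on $\fg$ such that
\begin{equation}\label{form}
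(a_{2s}|b)=\langle a,b\rangle,\qquad a\in E_{s+1},\ b\in E.
\end{equation}
This is the form used in the introduction. The group $\rO$ acts faithfully on $E$, and hence on $\cG$.

\subsection{Deformations and families}
Let $A$ be as in Theorem \ref{main}. A {\it deformation} of $\cG$ over $A$ is a vertex algebra $\cV$ over $A$, whose weight spaces are free of finite rank, together with an isomorphism $\cV/\fm\cV\cong\cG$. By Nakayama's lemma, any homogeneous lifts of a basis of $E$ freely generate $\cV$. Isomorphisms of deformations are required to induce the identity on $\cG$.

Let $F$ be a Dedekind domain over $\C$, not a field, all of whose maximal ideals have residue field $\C$. Examples are the coordinate rings of smooth irreducible affine curves, and the rings $F_K$ of \cite{CL1,ACKL} for $K\neq\emptyset$. A {\it one-parameter family} is a strongly finitely generated vertex algebra $\cW$ over $F$ whose weight spaces are free of finite rank. Its fiber at a maximal ideal $k$ is denoted by $\cW^k$. We call $\cW$ {\it conformal} if, over the fraction field of $F$, it contains an even element $L$ of weight $2$ with $L_{(0)}=\partial$. This is the only property of a conformal vector that we need.

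A classical limit gives rise to a free limit. Suppose that the brackets of the free generators are divisible by a local parameter $\hbar$, and that after division by $\hbar$ their constant terms at $\hbar=0$ are as in \eqref{gff}. If we adjoin $\ep=\sqrt\hbar$ and divide the generators by $\ep$, the resulting family has fiber $\cG$ at $\ep=0$.

\subsection{The Lie algebra of modes}
For a vertex algebra $\cV$, the space
$$\fL(\cV)=\cV[t]/(\partial+\partial_t)\cV[t],\qquad [at^m,bt^n]=\sum_{j\geq0}\binom mj(a_{(j)}b)\,t^{m+n-j},$$
is a Lie superalgebra, in which $1\cdot t^m=0$ for all $m\geq0$.

Suppose that $A$ is local Artinian or $\C[[\ep]]$, that $\cV/A1$ is free over $A$, and that $\partial$ is injective on its reduction modulo $\fm$. Then $\fL(\cV)$ is the cokernel of the endomorphism $\partial+\partial_t$ of the free module $(\cV/A1)[t]$, and this endomorphism is injective modulo $\fm$. So $\fL(\cV)$ is flat over $A$, and
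\begin{equation}\label{flat}
\fm^i\fL(\cV)/\fm^{i+1}\fL(\cV)=(\fm^i/\fm^{i+1})\otimes\fL(\cV/\fm\cV).
\end{equation}
This applies to all vertex algebras below, since their reductions are differential polynomial algebras.

The linear part of $\fL(\cG)$ is $E[t]$. Define an injective linear map
$$X:\fg\to\fL(\cG),\qquad X_{a_m}=a\,t^m/m!,\qquad a\in E_{s+1},\quad 0\leq m\leq2s.$$
We call the elements $X_y$ {\it wedge modes}. By \eqref{vanish}, they are central in $\fL(\cG)$. Note that $X_{fy}=\partial_tX_y$ in $E[t]$.

\section{$\cW$-algebras of quadratic Lie superalgebras}\label{sect:ds}
In this section $A$ is any commutative $\C$-algebra and $\mu\in A\otimes\M$ is a Lie structure. We recall the reduction of \cite{KRW,KW}, in a form where $f$ enters only as a derivation.

\subsection{The BRST complex}
Let $\fn=\fg_{>0}$, with homogeneous basis $\{u_\alpha\}$. Since $f$ is a derivation which is skew for the form,
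$$\omega(a,a')=(fa|a')$$
is a $2$-cocycle on $\fg_A$. Let $C(\mu)$ be the vertex algebra freely generated by currents $a\in\fg$, fields $\Phi_v$ for $v\in\fg_{1/2}$, and ghosts $b_\alpha,c^\alpha$ of parity opposite to $u_\alpha$. The nonzero brackets are
\begin{gather*}
[a_\lambda a']=[a,a']+\lambda(a|a')-\omega(a,a'),\\
[{\Phi_v}_\lambda\Phi_{v'}]=\omega(v,v'),\qquad [{b_\alpha}_\lambda c^\beta]=\delta_{\alpha,\beta}.
\end{gather*}
For $a,u_\alpha\in\fg_j$, the fields $a$ and $b_\alpha$ have weight $1-j$, and $c^\alpha$ has weight $j$. The fields $\Phi_v$ have weight $1/2$. The ghost numbers of $c^\alpha$ and $b_\alpha$ are $1$ and $-1$.

We extend $v\mapsto\Phi_v$ and $u_\alpha\mapsto b(u_\alpha)=b_\alpha$ to linear maps on $\fg$ which vanish on the other graded components, and we set $c(a)=\sum_\alpha(u_\alpha|a)c^\alpha$. The fields $T_u=u+\Phi_u$ for $u\in\fn$ satisfy $[{T_u}_\lambda T_{u'}]=T_{[u,u']}$, and the Killing form of $\fn_A$ vanishes because $\fn$ is positively graded. Therefore the zero mode $d$ of
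$$Q=\sum_\alpha T_{u_\alpha}c^\alpha-\frac12\sum_{\alpha,\beta}\no{b([u_\alpha,u_\beta])c^\alpha c^\beta}$$
satisfies $d^2=0$. By Wick's theorem,
\begin{equation}\label{dgen}
\begin{gathered}
da=c(fa)+\partial c(a)+\sum_\alpha c^\alpha[u_\alpha,a],\qquad d\Phi_v=-c(fv),\\
db(u)=T_u+\sum_\alpha\no{b([u,u_\alpha])c^\alpha},\\
\sum_\gamma(dc^\gamma)u_\gamma=-\frac12\sum_{\alpha,\beta}c^\alpha c^\beta[u_\alpha,u_\beta],
\end{gathered}
\end{equation}
where $u\in\fn$, and the last line is an identity in $C(\mu)\otimes\fn$.

For $a\in\fg_{\leq0}$, let $J^a=a+\sum_\alpha\no{b([a,u_\alpha])c^\alpha}$. The ghost term is the current for the action of $\fg_{\leq0}$ on $\fg/\fg_{\leq0}\cong\fn$. Hence $[{J^a}_\lambda J^{a'}]$ is $J^{[a,a']}$ plus a scalar multiple of $\lambda$, and $[{J^a}_\lambda c^\beta]$ is linear in the $c^\alpha$. From \eqref{dgen} and the Jacobi identity we get, as in \cite[Section 2]{KW},
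\begin{equation}\label{dJ}
\begin{split}
dJ^a={}&c(fa)+\partial c(a)\\
&+\sum_\alpha\Big(\no{c^\alpha J^{[u_\alpha,a]_{\leq0}}}-c^\alpha\Phi_{[u_\alpha,a]}+\tau(u_\alpha,a)\,\partial c^\alpha\Big).
\end{split}
\end{equation}
Here the subscript $\leq0$ denotes projection to $\fg_{\leq0}$. The scalar $\tau(u,a)$ comes from reassociating the cubic ghost term. Up to sign, it is the supertrace on $\fn_A$ of $\ad u\circ\mathrm{pr}_\fn\circ\ad a$.

It follows that the fields $J^a$, $\Phi_v$ and $c^\alpha$ freely generate a $d$-stable subalgebra $C^-(\mu)$. It lies in nonnegative ghost numbers, and its weight spaces are free of finite rank. Define
$$\cW(\mu)=H^0(C^-(\mu),d)\subset C^-(\mu).$$
An element $g\in\rO(A)$ induces an isomorphism $\cW(\mu)\to\cW(g\mu)$.

\begin{remark}\label{krw}
Suppose that $A$ is a field and the action comes from a triple $\{e,h,f\}\subset\fg_A$. Then $\omega(a,a')=(f|[a,a'])$, and the fields $a-(f|a)$ generate the affine vertex algebra of level $B=(\cdot|\cdot)$. In terms of these fields, $C(\mu)$ is the complex of \cite{KRW}. The inclusion of $C^-(\mu)$ is a quasi-isomorphism by the tensor decomposition in \cite[Section 4]{KW}, which does not use simplicity of $\fg$. So $\cW(\mu)=\cW^B(\fg,f)$. Replacing $\mu$ by $\mu/\kappa$ amounts to replacing $B$ by $\kappa^2B$.
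\end{remark}

The next result is the structure theorem of \cite{dBT,KW}. We include a proof, since we need it over an arbitrary base.

\begin{prop}\label{structure}
The complex $C^-(\mu)$ is split, and exact in positive ghost numbers. The algebra $\cW(\mu)$ is freely generated by elements indexed by a basis of $E$, with the same weights and parities. Its formation commutes with base change.
\end{prop}

\begin{proof}
Define an increasing filtration on $C^-(\mu)$ by
$$\deg J^a=j+\tfrac12\ \ (a\in\fg_{-j}),\qquad \deg c^\alpha=j+\tfrac12\ \ (u_\alpha\in\fg_j),\qquad \deg\Phi_v=0,$$
with $\partial$ of degree zero. Brackets among the $J^a$ and $c^\alpha$ lower the degree, so these fields become central in $\gr C^-(\mu)$. In \eqref{dgen} and \eqref{dJ}, the terms $c(fa)$ and $c(fv)$ raise the degree by $1$, and all other terms in the differentials of these generators raise it by at most $1/2$. After shifting the filtration by the ghost number, the associated graded differential is therefore
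$$J^a\mapsto c(fa),\qquad\Phi_v\mapsto-c(fv),\qquad c^\alpha\mapsto0.$$

Now $f$ maps $\fg_{\leq1/2}$ onto $\fg_{<0}$ with kernel $E$, and $c(\cdot)$ identifies $\fg_{<0}$ with the span of the $c^\alpha$. So as a complex, $\gr C^-(\mu)$ is the symmetric algebra of a split two-term complex with cohomology $A[\partial]\otimes E$ in degree zero. Its cohomology is the differential polynomial algebra on the $J^a$, $a\in E$.

The filtration is finite in each weight. Hence $C^-(\mu)$ is exact in positive degrees, and each $J^a$ with $a\in E$ is the leading term of a cocycle. Any choice of such cocycles freely generates $\cW(\mu)$. Finally, a bounded complex of finite free modules in nonnegative degrees which is exact in positive degrees is split, so its cohomology commutes with base change.
\end{proof}

\subsection{The case $\mu=0$}
Write $d_0$ for the differential of $C(0)$. As with $\cG$, we identify $C(0)$ with a differential polynomial algebra, of which $d_0$ is a derivation. As generators we take those of $C^-(0)$ together with $b(u)$ and $T_u=d_0b(u)$ for $u\in\fn$. Setting the latter equal to zero gives a projection
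$$p:C(0)\to C^-(0)$$
which commutes with $\partial$ and $d_0$. It kills all elements of ghost number $-1$, and therefore all coboundaries of ghost number zero. We also write $p$ for the induced linear map on $\fL(C(0))$.

For $a\in E_{s+1}$, set
$$w^a=p\Big(\sum_{i=0}^{2s}(-\partial)^ia_i\Big).$$
By \eqref{dgen}, the differential of the sum telescopes to a multiple of $\partial^{2s+1}c(a_{2s})=0$. So $w^a$ is a cocycle with leading term $a$.

The only generators of $C^-(0)$ with nonzero brackets are the currents in $\fg_0$ and the $\Phi_v$. Thus only one term of $w^a$ contributes to brackets. It is $(-\partial)^sa_s$ if $s\in\Z$, and $-(-\partial)^{s+1/2}\Phi_{a_{s+1/2}}$ otherwise. In both cases, invariance of the form gives
$$[{w^a}_\lambda w^b]=(a_{2s}|b)\lambda^{2s+1}.$$
By \eqref{form} and Proposition \ref{structure}, the map $a\mapsto w^a$ identifies $\cG$ with $\cW(0)$. In particular, $\cW(\mu)$ is a deformation of $\cG$ if $A$ is as in Theorem \ref{main} and $\mu\in\fm\otimes\M$.

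The $w^a$ are part of a set of differential polynomial generators of $C^-(0)$. So $\cG$ is a $\C[\partial]$-direct summand, and $\fL(\cG)\to\fL(C^-(0))$ is injective.

\subsection{Wedge modes}
For $y\in\fg$, let $Z_y\in\fL(C(\mu))$ be the class of the current-valued polynomial $e^{tf}y$. Since $f$ is a derivation,
\begin{equation}\label{ZZ}
[Z_y,Z_z]=Z_{[y,z]}.
\end{equation}

Suppose that $\mu=0$. The bracket of a mode $\xi(t)\in\fg[t]$ with a current $a$ is then the scalar function $((\partial_t-f)\xi|a)$, and $\xi$ acts on polynomials in the generators as a derivation. Since $(\partial_t-f)e^{tf}y=0$, the element $Z_y$ is central in $\fL(C(0))$. Integrating by parts,
$$Z_{a_m}=\sum_i a_i\,\partial_t^i(t^m/m!)=\Big(\sum_i(-\partial)^ia_i\Big)t^m/m!.$$
Therefore, in $\fL(C(0))$,
\begin{equation}\label{XZ}
p(Z_y)=X_y,\qquad Z_y=X_y+d_0\gamma_y,
\end{equation}
where $\gamma_y$ is a $\C$-linear combination of the modes $b_\alpha t^n$.

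\begin{lemma}\label{wedge}
Let $A$ be local Artinian with $\fm^2=0$, and let $\mu\in\fm\otimes\M$. For any lifts $\tilde X_y\in\fL(\cW(\mu))$ of the wedge modes,
$$[\tilde X_y,\tilde X_z]=X_{[y,z]}\quad\text{in}\quad\fm\fL(\cW(\mu))=\fm\otimes\fL(\cG).$$
In particular, $\cW(\mu)$ is a trivial deformation only if $\mu=0$.
\end{lemma}

\begin{proof}
The Jacobi identity is quadratic, so every such $\mu$ is a Lie structure. Since the $X_y$ are central, the left side lies in $\fm\otimes\fL(\cG)$ and does not depend on the lifts.

In $\fL(C(\mu))$, put $Y_y=\tilde X_y+d\gamma_y$. By \eqref{XZ}, $Y_y\equiv Z_y$ modulo $\fm$. As $Z_y$ is central modulo $\fm$ and $\fm^2=0$, we get $[Y_y,Y_z]=[Z_y,Z_z]=Z_{[y,z]}$. On the other hand,
$$[Y_y,Y_z]=[\tilde X_y,\tilde X_z]+d\Gamma,\qquad\Gamma=[\gamma_y,Y_z]+[\tilde X_y,\gamma_z].$$
The elements $X_y$ and $Z_z$ contain no ghosts, so $\Gamma\equiv0$ modulo $\fm$ and $d\Gamma=d_0\Gamma$. We now apply $p$ to this identity in $\fm\otimes\fL(C(0))$ and use \eqref{XZ}. The last assertion follows because in a trivial deformation the lifts can be chosen central.
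\end{proof}

\section{Deformations of generalized free field algebras}\label{sect:def}
Let $A'\to A\leftarrow A''$ be maps of local Artinian $\C$-algebras with residue field $\C$, one of them surjective. A finite free module over $A'\times_AA''$ is the same thing as a pair of finite free modules over $A'$ and $A''$ with an identification over $A$. Applying this to each weight space shows that the same is true for deformations of $\cG$. So the functor of isomorphism classes of deformations satisfies Schlessinger's conditions (H1) and (H2) \cite{S}. In particular, the set $T$ of isomorphism classes of deformations over $\C[\delta]/(\delta^2)$ is a vector space.

\subsection{First-order deformations}
Let $w_1,\dots,w_r$ be a homogeneous basis of $E$, with weights $\Delta_i$. Let $\Theta$ be the differential polynomial algebra on variables $\theta_i$, where $\theta_i$ has weight $1-\Delta_i$ and parity opposite to $w_i$. We regard $\Theta$ as a commutative vertex algebra. For a vertex algebra $\cV$, the space
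$$\fh(\cV)=(\cV\otimes\Theta)/\partial(\cV\otimes\Theta)$$
is a Lie superalgebra under the zeroth product. It is graded by weight and by degree in the $\theta_i$.

Set $\Omega=\cG\otimes\Theta$ and $q_0=\sum_iw_i\otimes\theta_i$. The zero mode of $q_0$ is
$$D=\sum_i\sum_{n\geq0}(w_i)_{(n)}\otimes\frac{\partial^n\theta_i}{n!}.$$
This is an odd derivation of the polynomial algebra $\Omega$, which preserves weight and commutes with $\partial$. It kills the $\theta_i$, and maps $E$ isomorphically onto the span of the elements $\partial^{2\Delta_i-1}\theta_i$. Hence $D^2=0$, and $\fh(\cG)=\Omega/\partial\Omega$ is a complex graded by $\theta$-degree.

\begin{lemma}\label{cohom}
For $n\geq1$, the weight one part of $H^n(\fh(\cG),D)$ is isomorphic to $S^{n+1}(\Pi\fg^*)^{\fsl_2}$, by a map which reverses parity. Here $\Pi$ denotes change of parity.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the quotient of $\Omega$ by the differential ideal generated by the $w_i$ and the $Dw_i$. As a complex, $\Omega$ is the tensor product of $\Lambda$ with a Koszul complex, so $H(\Omega,D)=\Lambda$.

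The algebra $\Lambda$ is freely generated by the $\partial^m\theta_i$ for $0\leq m\leq2\Delta_i-2$. For fixed $i$, these have weights $1-\Delta_i,\dots,\Delta_i-1$, and $\partial$ acts on their span as a single Jordan block. So $\Lambda\cong S(\Pi\fg^*)$ as an $\fsl_2$-module, with weight equal to the eigenvalue of $h/2$ and with $\partial$ as the raising operator.

The map $\partial$ is injective on $\Omega/\C$. Using subscripts for weights, we get an exact sequence
$$\Lambda^n_0\xrightarrow{\ \partial\ }\Lambda^n_1\longrightarrow H^n(\fh(\cG))_1\longrightarrow\Lambda^{n+1}_0\xrightarrow{\ \partial\ }\Lambda^{n+1}_1.$$
In a finite-dimensional $\fsl_2$-module, the raising operator from weight $0$ to weight $1$ is surjective, and its kernel is the space of invariants. The connecting map is odd, since $D$ is.
\end{proof}

\begin{prop}\label{tangent}
\begin{itemize}
\item[(a)] The map $\M\to T$ sending $\mu$ to $\cW(\delta\mu)$ is an isomorphism.
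\item[(b)] The even, weight-preserving derivations of $\cG$ are the elements of $\Lie\rO$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\cV$ be a first-order deformation. Choose lifts $W_i$ of the $w_i$, and set $q=\sum_iW_i\otimes\theta_i$. This element is odd of weight one. In positive $\theta$-degree, $\partial$ is injective on $\Omega$, so that $\delta\fh(\cV)\cong\fh(\cG)$ there. The bracket $[q_0,q_0]$ is represented by an element $\sigma\in1\otimes\Theta$, which is central in $\fh(\cV)$. Thus
$$[q,q]=\sigma+\delta P,$$
where $P\in\fh(\cG)$ is even, of $\theta$-degree two and weight one.

The identity $[q,[q,q]]=0$ gives $DP=0$. Changing the lifts replaces $q$ by $q+\delta\rho$ with $\rho=\sum_i\rho_i\otimes\theta_i$, and replaces $P$ by $P+2D\rho$. Integration by parts shows that every odd element of $\fh(\cG)$ of $\theta$-degree one and weight one has this form, for unique $\rho_i$. We obtain a map from $T$ to the even part of $H^2(\fh(\cG))_1$. It is linear, because the construction is compatible with the fiber products and base changes that define the linear structure on $T$.

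Suppose that the class of $P$ vanishes. Then we can choose the lifts so that $[q,q]=\sigma$. Replace $\theta_j$ by $\theta_j+\theta'_j$ for a second set of variables $\theta_j'$. The part of $[q,q]$ which is linear in the $\theta'_j$ is $2\sum_j(q_{(0)}W_j)\theta'_j$. Its class modulo $\partial$ determines each $q_{(0)}W_j$, and hence all the products $(W_i)_{(n)}W_j$ for $n\geq0$. So the $W_i$ satisfy \eqref{gff} exactly. They define a homomorphism $\cG\otimes\C[\delta]/(\delta^2)\to\cV$, which is an isomorphism by Nakayama's lemma.

Our map is therefore injective. The odd part of $S^3(\Pi\fg^*)^{\fsl_2}$ is $\M$, so Lemma \ref{cohom} gives $\dim T\leq\dim\M$. The map $\M\to T$ is linear, being the tangent map of a morphism of functors, and it is injective by Lemma \ref{wedge}. This proves (a).

For (b), a derivation $\psi$ is determined by $\rho=\sum_i\psi(w_i)\otimes\theta_i\in\fh(\cG)$, and $2D\rho=\psi(\sigma)=0$. There are no nonzero coboundaries of $\theta$-degree one and weight one, since $DE_1\subset\partial\Omega$. By Lemma \ref{cohom}, the dimension of the space of derivations is at most that of the even part of $S^2(\Pi\fg^*)^{\fsl_2}$, which is $\dim\rO$. Since $\Lie\rO$ acts faithfully, the claim follows.
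\end{proof}

\subsection{Second-order deformations}
The wedge modes detect the Jacobi identity one order later.

\begin{lemma}\label{second}
Let $A$ be local Artinian with $\fm^3=0$, let $\cV$ be a deformation over $A$, and let $\mu\in\fm\otimes\M$. If $\cV/\fm^2\cV\cong\cW(\mu\bmod\fm^2)$, then $\mu$ is a Lie structure.
\end{lemma}

\begin{proof}
Choose an $A$-linear lift $\tilde X:\fg_A\to\fL(\cV)$ of $X$, and let $[\cdot,\cdot]$ be the bracket on $\fg_A$ defined by $\mu$. By Lemma \ref{wedge},
$$[\tilde X_y,\tilde X_z]\equiv\tilde X_{[y,z]}\mod\fm^2\fL(\cV).$$
Since $X_x$ is central and $\fm^3=0$, the element $\tilde X_x$ commutes with $\fm^2\fL(\cV)$. As $[y,z]\in\fm\fg_A$, we obtain the exact equalities
$$[\tilde X_x,[\tilde X_y,\tilde X_z]]=[\tilde X_x,\tilde X_{[y,z]}]=\tilde X_{[x,[y,z]]}.$$
The Jacobi identity in $\fL(\cV)$ now shows that $\tilde X$ kills the Jacobiator of $\mu$, which takes values in $\fm^2\otimes\fg$. By \eqref{flat} and the injectivity of $X$, the Jacobiator is zero.
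\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove (a) for Artinian $A$. Let $S=\C[[\M^*]]$, with maximal ideal $\fp$ and tautological element $\mu^{\rm univ}\in\fp\otimes\M$. Let $\fj\subset S$ be the ideal generated by the components of the Jacobiator of $\mu^{\rm univ}$. These are homogeneous quadrics, so
\begin{equation}\label{quadrics}
\fj\cap\fp^3=\fp\fj.
\end{equation}

Since $T$ is finite-dimensional, \cite[Theorem 2.11]{S} provides a hull. This is a complete local ring $H$ with tangent space $T$, carrying a formal deformation from which every deformation over an Artinian ring, and every compatible system of isomorphism classes of such deformations, is induced. In particular, $\cW(\mu^{\rm univ})$ is induced by a homomorphism $H\to S/\fj$. By Proposition \ref{tangent}, this map is an isomorphism on cotangent spaces. Lifting it to an isomorphism of power series rings, we may write
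$$H=S/\fa,\qquad\fa\subset\fj,$$
in such a way that $H\to S/\fj$ is the quotient map.

Over $S/\fp^2$, the versal deformation is $\cW(\mu^{\rm univ})$. Lemma \ref{second}, applied over $S/(\fa+\fp^3)$, gives $\fj\subset\fa+\fp^3$. Since $\fa\subset\fj$, it follows from \eqref{quadrics} that $\fj=\fa+\fp\fj$. By Nakayama's lemma, $\fa=\fj$. So $\cW(\mu^{\rm univ})$ is the versal deformation, which proves (a) in this case.

Next we prove (b) for Artinian $A$, by induction on $\dim A$. Let $I$ be a one-dimensional ideal with $\fm I=0$, and let $\psi:\cW(\mu)\to\cW(\mu')$ be an isomorphism. Modulo $I$, it is induced by an element of $\rO(A/I)$. This element lifts to $\rO(A)$, since $\rO$ is smooth. So we may assume that $\mu'=\mu+\nu$ with $\nu\in I\otimes\M$, and that $\psi$ is the identity modulo $I$.

The pairs $(\mu,\mu)$ and $(\mu,\mu')$ are Lie structures over $A\times_{A/I}A$, and $(\mathrm{id},\psi)$ is an isomorphism between their reductions. We change base along
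$$A\times_{A/I}A\to\C\oplus I,\qquad(x,x+i)\mapsto(x\bmod\fm)+i,$$
and find that $\cW(\nu)$ is trivial. Hence $\nu=0$ by Lemma \ref{wedge}. Now $\psi=1+\psi_1$, where $\psi_1\in I\otimes\Lie\rO$ by Proposition \ref{tangent}(b). So $\psi$ is induced by $1+\psi_1\in\rO(A)$. Uniqueness follows by the same induction, because $\Lie\rO$ acts faithfully on $\cG$.

Finally, let $A$ be complete. Part (b) follows by passing to the limit. For (a), let $\cV$ be a deformation and choose isomorphisms $\cW(\mu_n)\to\cV/\fm^n\cV$. By (b) and the smoothness of $\rO$, we can modify them successively so that they are compatible. Their limit in each weight space is the required isomorphism.
\end{proof}

\section{Conformal vectors and one-parameter families}\label{sect:conformal}
Let $R=\C[[\ep]]$ and $\K=\C((\ep))$. To deduce Theorem \ref{families}, we must show that a conformal vector forces the action of $\fsl_2$ to be inner. Some care is needed, since the conformal vector can have a pole of any order at $\ep=0$.

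\begin{thm}\label{inner}
Let $\mu\in\ep R\otimes\M$ be a Lie structure. Suppose that $\cW(\mu)\otimes_R\K$ contains an even element $L$ of weight $2$ with $L_{(0)}=\partial$. Then the action of $\fsl_2$ on $\fg_\K$ is induced by a homomorphism $\fsl_2\to\fg_\K$.
\end{thm}

\begin{proof}
Write $C=C(\mu)$. We call an operator on $\fg_\K$ or on $C\otimes_R\K$ {\it integral} if it preserves $\fg_R$ or $C$, respectively.

{\it Step 1: choice of the weight two generators.} By Proposition \ref{structure}, there is an $R$-linear map $\eta$ on $C^-(\mu)$, homogeneous and of ghost number $-1$, with $d\eta d=d$. For $v\in E_2\otimes\K$, set
$$x^v=J^v-\partial J^{v_1},\qquad U^v=x^v-\eta\,dx^v\in\cW(\mu)\otimes_R\K.$$
If $v\in E_2$, then $U^v$ is a lift of $w^v$.

Suppose that $\ep^m\ad v$ is integral. Then so is $\ep^m\ad v_1$, because $\ad v_1$ is a constant multiple of $[e,\ad v]$. In $dx^v$, the contributions from the first line of \eqref{dJ} cancel, and every other term is linear in $\ad v$ or $\ad v_1$. Therefore
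\begin{equation}\label{estimate}
U^v\in v-\partial v_1+\ep^{-m}C.
\end{equation}
Since $fv=0$, the zero mode $v_{(0)}$ acts as $\ad v$ on the currents and kills the other generators. So $\ep^mU^v_{(0)}$ is integral.

{\it Step 2: $f$ is inner modulo $\ep$.} Choose lifts $W^a$ of the $w^a$, and write
$$L=U^v+N+\partial L',$$
where $N$ is a $\K$-linear combination of ordered products $\no{W^aW^b}$ with $a,b\in E_1$. Let $n\geq0$ be minimal such that $\ep^n\ad v$ is integral and $\ep^nN\in\cW(\mu)$. Let $\phi\in\End\fg$ be the reduction of $\ep^n\ad v$ modulo $\ep$. By \eqref{estimate}, the mode $\ell=Lt^0$ satisfies
\begin{equation}\label{ell}
\ell\in Z_v+\ep^{-n}\fL(C),
\end{equation}
and $\ep^n\ad\ell$ preserves $\fL(C)$.

Let $\tilde X_y$ be obtained from $X_y$ by replacing each $w^a$ by $W^a$. Since $L_{(0)}=\partial$, we have $[\ell,\tilde X_y]=-\tilde X_{fy}$. Put $Y_y=\tilde X_y+d\gamma_y$, so that $Y_y\equiv Z_y$ modulo $\ep$. As $d\ell=0$,
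$$\ep^n[\ell,Y_y]=-\ep^n\tilde X_{fy}+d\big(\ep^n[\ell,\gamma_y]\big).$$
Reduce this modulo $\ep$. By \eqref{ZZ}, \eqref{ell} and the centrality of $Z_y$ in $\fL(C(0))$, the left side becomes $Z_{\phi y}$. Applying $p$, we find that $\phi=-f$ if $n=0$, and that $\phi=0$ if $n>0$.

Suppose that $n>0$. Then $\ep^{n-1}\ad v$ is integral. By minimality of $n$, the reduction $\bar N\in\cG$ of $\ep^nN$ is nonzero. By Step 1, the equation
$$\ep^n\partial=\ep^nU^v_{(0)}+\ep^nN_{(0)}$$
on $\cW(\mu)$ reduces to $\bar N_{(0)}=0$. But $\bar N$ is a nonzero quadratic polynomial in $E_1$, and the form on $E_1$ is nondegenerate, so $\bar N_{(0)}E_1\neq0$. Hence $n=0$, and $f+\ad v\in\ep\End\fg_R$.

{\it Step 3: the action is inner.} Taking the commutator with $e$, we see that the derivation $\xi=h+\ad(ev)$ lies in $\ep\End\fg_R$. So $2$ is not an eigenvalue of $[\xi,\cdot\,]$ on $\End\fg_\K$, nor on the subquotient $\Der(\fg_\K)/\ad\fg_\K$. On this subquotient $\xi$ acts in the same way as $h$, and $[h,e]=2e$. Therefore $e$ is inner. The inner derivations form an ideal, so all of $\fsl_2$ acts by inner derivations. Finally, the resulting homomorphism $\fsl_2\to\ad\fg_\K$ lifts to $\fg_\K$, because central extensions of $\fsl_2$ split.
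\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
Identify the completion of $F$ at the free limit with $R$. By Theorem \ref{main}, there are a Lie structure $\mu\in\ep R\otimes\M$ and an isomorphism
$$\iota:\cW\otimes_F\K\to\cW(\mu)\otimes_R\K.$$
If $\cW$ is conformal, Theorem \ref{inner} also gives a triple in $\fg_\K$ which induces the action of $\fsl_2$.

Let $F'\subset\K$ be a finitely generated $F$-subalgebra containing the coordinates of $\mu$, and of the triple in the conformal case. Let $\cW'$ be the reduction associated with $\mu$ over $F'$. Both $\cW\otimes_FF'$ and $\cW'$ are strongly finitely generated and compatible with enlarging $F'$. So after adjoining finitely many elements to $F'$, we may assume that $\iota$ and $\iota^{-1}$ carry the generators of each into the other. Then $\iota$ restricts to an isomorphism $\cW\otimes_FF'\cong\cW'$.

Since $F'$ is a domain, finitely generated over its subring $F$, there is a nonzero $x\in F$ such that every homomorphism $F\to\C$ not vanishing on $x$ extends to $F'$ \cite[Proposition 5.23]{AM}. Only finitely many maximal ideals $k$ contain $x$. For all other $k$, we specialize $\iota$ along such an extension, and apply Proposition \ref{structure} and Remark \ref{krw}.
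\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
In a freely generated vertex algebra with the given weights and parities, all products of ordered monomials are given by universal polynomials in the structure constants; see \cite{DSK1}. Indeed, one reorders a product of modes of generators by the commutator formula. This terminates because each commutator lowers the sum of the weights of the generators involved. So the structure constants determine the algebra, those which occur form a Zariski closed set $\mathcal Z$, and there is a tautological vertex algebra over $\C[\mathcal Z]$.

Let $\mathcal Y\subset\mathcal Z$ consist of the points whose algebra has an even element $L$ of weight $2$ with $L_{(0)}=\partial$, but is not isomorphic to any $\cW^B(\fg,f)$. The first condition is the solvability of a finite linear system. The points isomorphic to some $\cW^B(\fg,f)$ form the image of a variety, namely the one parametrizing a Lie structure $\mu$, a triple inducing the action, and a free generating set of $\cW(\mu)$. Hence $\mathcal Y$ is constructible.

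Suppose that the point $\cG$ lies in the closure of $\mathcal Y$. Then there is a morphism from a smooth irreducible affine curve to $\mathcal Z$ which sends one point to $\cG$ and all but finitely many points into $\mathcal Y$. The induced family has a free limit. It is conformal, since a linear system which is solvable at infinitely many points of a curve is solvable over its function field. This contradicts Theorem \ref{families}, so we can take $U$ to be the complement of the closure of $\mathcal Y$.
\end{proof}

\section{Uniqueness of $\cW$-algebras: some explicit results}\label{sect:unique}
Let $\cW$ be a one-parameter family with a free limit, and write its completion as $\cW(\mu)$ with $\mu=\ep\mu_1+O(\ep^2)$. The lowest-order term of the Jacobi identity shows that $\mu_1$ is a complex Lie structure. By Lemma \ref{wedge}, it is determined by the OPEs of $\cW$ through
$$[\tilde X_y,\tilde X_z]\equiv\ep X_{[y,z]_{\mu_1}}\mod\ep^2.$$
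The wedge algebra of $\cW$ is $(\fg,\mu_1)$, with its action of $\fsl_2$.

\subsection{The case of a semisimple wedge algebra}
We prove Theorem \ref{unique}(a). Let $\fs=\bigoplus_i\fs_i$ be the wedge algebra. The bracket $\mu/\ep$ is a formal deformation of $\fs$. Since $H^2(\fs,\fs)=0$, there is an isomorphism $(\fg_R,\mu/\ep)\cong\fs\otimes R$ which is the identity modulo $\ep$.

The action of $\fsl_2$ becomes a homomorphism $\fsl_2\to\Der(\fs\otimes R)=\fs\otimes R$. Since $H^1(\fsl_2,\fs)=0$, it is conjugate to its reduction modulo $\ep$. The invariant form becomes an $R$-linear combination of the Killing forms of the $\fs_i$. By Remark \ref{krw},
$$\cW\otimes_F\K\cong\bigotimes_i\cW^{\ell_i}(\fs_i,f_i),\qquad\ell_i\in\ep^{-2}R^\times.$$
We now specialize as in the proof of Theorem \ref{families}, including the $\ell_i$ in $F'$. \qed

\subsection{The case of one generator of weight two}
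We prove Theorem \ref{unique}(b). The space of generators of weight $\Delta$ means the quotient of the weight $\Delta$ subspace by the span of all derivatives and all normally ordered products of elements of positive weight. The weight one subspace acts on it by zero modes.

By Theorem \ref{families}, we may assume that $\cW^k=\cW^B(\fg,f)$. Since $\dim E_2=1$, the span $\fs$ of the triple is the only three-dimensional summand of $\fg$, and $B$ is nondegenerate on it. Let $\fg^\natural$ be its centralizer, so that $\fg'=[\fs,\fg]$ is the orthogonal complement of $\fg^\natural$.

Let $\fa$ be an ideal which does not contain $\fs$. Then $\fa$ has no three-dimensional summand, so the ideal $\fa^\perp$ contains $\fs$, and hence $\fg'$. Thus $\fa\subset\fg^\natural$, and $[\fa,\fg']\subset\fa\cap\fg'=0$.

For $a\in\fa$, it follows that $J^a=a$ is a cocycle of weight one. Its zero mode preserves the filtration in the proof of Proposition \ref{structure}. It kills the leading term $J^b$ of each generator of weight $\Delta>1$, since $b\in\fg'$. So it sends this generator to an element of degree less than $\Delta-\frac12$, whose expansion in ordered monomials contains no generator of weight $\Delta$. By the faithfulness hypothesis, $\fa=0$.

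If instead $\fa$ contains $\fs$, then $\fa^\perp$ does not, so $\fa^\perp=0$ and $\fa=\fg$. Therefore $\fg$ is simple. \qed

\medskip

When there are no fields of weight one, the faithfulness hypothesis is vacuous. Lie-theoretic lists of the possible weights in this situation appear in \cite{BW}. We can now identify the algebras themselves.

\begin{cor}
Let $\cW$ be a purely even conformal family with a free limit, whose generators have weights $2,\Delta_2,\dots,\Delta_r$ with all $\Delta_i>2$. Then all but finitely many fibers are of the form $\cW^\ell(\fg,f)$, where $\fg$ is a simple Lie algebra and $f$ is distinguished. If $r\leq3$, they are principal $\cW$-algebras of type $A_1$, $A_2$, $B_2$, $G_2$, $A_3$, $B_3$ or $C_3$.
\end{cor}

\begin{proof}
By Theorem \ref{unique}(b), $\fg$ is simple, and $f$ is distinguished because $\fg^\natural=E_1=0$. We have $r=\dim\fg^f$. This equals the rank of $\fg$ if $f$ is principal, and exceeds it by at least two otherwise. Every nonzero nilpotent in $\fsl_2$ is principal, so $r\leq3$ forces $f$ to be principal and $\fg$ to have rank $r$.
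\end{proof}

\end{document}
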